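\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conventions}[theorem]{Conventions}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Fl}{Fl}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\O{\mathcal{O}}
\def\A{\mathcal{A}}
\def\E{\mathcal{E}}
\def\G{\mathcal{G}}
\def\L{\mathcal{L}}
\def\M{\mathcal{M}}
\def\pt{\mathrm{pt}}

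\title{Equivariant cobordism modulo flops\\ is equivariant elliptic cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Grojnowski's equivariant elliptic cohomology has geometric models built from loop spaces. These are defined over the complex numbers and do not reach the integral theory of Lurie and Gepner--Meier.

We give an integral geometric model. For every compact Lie group $G$, the quotient of $G$-equivariant complex cobordism by flops becomes a cohomology theory once certain nonequivariant classes are inverted. No prime is inverted. For a torus, this theory is the pullback of the Gepner--Meier theory, and over $\C$ of Grojnowski's theory, along an explicit faithfully flat cover. For general $G$ it is determined by tori through descent.
\end{abstract}

\section{Introduction}

A class in equivariant K-theory is represented by vector bundles. The definitions of equivariant elliptic cohomology supply no such representatives. Grojnowski \cite{Gr} glues Borel cohomology groups of fixed point sets over a complex elliptic curve. Lurie \cite{Lu} and Gepner and Meier \cite{GM} obtain an integral theory from a spectral elliptic curve, and extend it formally from abelian groups to all compact Lie groups. Gepner and Meier single out the lack of a known geometric construction as the most important difference between their theory and K-theory \cite[\S1.2]{GM}.

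Most work on this problem uses loop spaces. Spong \cite{Sp} showed that, for a torus, Grojnowski's theory is computed by a version of Rezk's double loop space construction \cite{Re} and, on equivariantly formal spaces, by Kitchloo's loop group K-theory \cite{Ki}. Berwick-Evans and Tripathy \cite{BET} gave a model using supersymmetric field theory. These models are complex analytic, so they do not see supersingular curves, where elliptic cohomology has height two. For loop spaces in algebraic geometry, see \cite{BK}.

Without a group action, there are geometric models which do reach height two. They are quotients of bordism, due to Kreck and Stolz \cite{KS} and to Totaro \cite{To}. Totaro proved that flops generate the rational kernel of the complex elliptic genus of Krichever \cite{Kr} and H\"ohn \cite{Ho}, and that $SU$-bordism modulo flops gives an elliptic homology theory over $\Z[1/2]$. Later nonequivariant results include \cite{LYZ}, \cite{BY} and \cite{Bu2}. We show that flops also produce the equivariant theory, integrally and for all compact Lie groups.

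Here are the results. The notation is explained after them.

\begin{theorem}[Theorem \ref{main}]\label{A}
For every compact Lie group $G$, the functor
\[
h_G^*(X):=S^{-1}\bigl(MU_G^*(X)/\mathrm{flops}\bigr)
\]
is a multiplicative cohomology theory on finite $G$-CW complexes, with Thom isomorphisms and induction isomorphisms. It satisfies descent along the flag manifold of any faithful representation, and so it is determined by its values on spaces with abelian isotropy groups.
\end{theorem}

\begin{theorem}[Theorem \ref{moduli} and Proposition \ref{flat}]\label{B}
Let $H$ be a compact abelian Lie group. The ring $R_H:=h_H^*(\pt)$ classifies elliptic curves $E$ with a nontorsion point, a homomorphism $\hat H\to E$ avoiding that point, and a Baker--Akhiezer coordinate. The forgetful map
\[
q:\Spec R_H\longrightarrow \E_H:=\Hom(\hat H,\E)
\]
is faithfully flat.
\end{theorem}

\begin{theorem}[Theorem \ref{comparison}]\label{C}
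Let $T$ be a torus. Let $\G^*$ be the sheaf-valued $T$-equivariant theory of Gepner and Meier for an elliptic curve $E$ over an \'etale affine chart of $\M$, or that of Grojnowski for a complex elliptic curve $E$. There is a multiplicative isomorphism of cohomology theories on finite $T$-CW complexes
\[
h_T^*(X)\otimes_{R_T}R_T^E\ \cong\ q^*\G^*(X).
\]
\end{theorem}

Here $MU_G^*$ is tom Dieck's equivariant complex cobordism. A flop replaces a submanifold $\P(V)$ with normal bundle $\O(-1)\otimes V'$ by $\P(V')$ with normal bundle $\O(-1)\otimes V$, where $V$ and $V'$ are $G$-vector bundles of the same rank. The multiplicative set $S\subset MU^*/\mathrm{flops}$ does not depend on $G$. It is generated by the discriminant and the division values of an explicit cubic (Definition \ref{defS}). We write $\E\to\M$ for the universal elliptic curve over $\Z$, and $R_T^E$ for the base change of $R_T$ from $\M$ to the base of $E$. The sheaf $\G^*(X)$ is recovered from $q^*\G^*(X)$ by a descent datum which also comes from cobordism (Remark \ref{descent}).

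The main idea is that the flop relations form a residue theorem on the equivariant formal group of $MU_H$. This residue theorem implies Liouville's theorem, which gives a Weierstrass equation over any ring and embeds every component of the formal group in the resulting curve. For nonabelian groups, the same relations and the Riemann--Roch theorem force the Gysin map of every projective bundle to be surjective. Descent to abelian groups, which is part of the definition in \cite{Lu} and \cite{GM}, is thus a theorem here.

We rely on Hausmann's computation of $MU_H^*$ \cite{Ha}. For the trivial group, the reading of flop invariance as a functional equation is well known (see \cite{We}), and the addition formula \eqref{add} is that of Krichever \cite{Kr} and Buchstaber \cite{Bu}. Proposition \ref{exact} is a case of equivariant Landweber exactness, which Li \cite{Li} has recently developed for abelian groups and applied to elliptic curves. We include a direct proof of the case that we need. Our model gives cohomology groups and sheaves of groups. It does not construct the $E_\infty$ structure of \cite{GM}, and it is not a model by field theories.

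\begin{conventions}
The letters $G$, $H$ and $T$ denote a compact Lie group, a compact abelian Lie group and a torus. The character group $\hat H$ is written additively. Subgroups are closed, vector bundles and representations are complex, and $\P(V)$ is the bundle of lines in $V$. A \emph{finite complex} is a compact space with the equivariant homotopy type of a finite equivariant CW complex. The origin of an elliptic curve is $O$. When a graded ring is said to classify something, its grading is ignored.
\end{conventions}

\section{Background}

This section collects the known results that we use, on cobordism, on equivariant formal groups and on the sheaf-valued theories.

\subsection{Equivariant cobordism}

A class in $MU_G^*(X)$ is represented by a $G$-map from a suspension of $X_+$ by a representation to the Thom space of a $G$-vector bundle \cite{tD}. This theory is the stabilisation of the bordism theory of stably complex $G$-manifolds (see \cite{BH} and the introduction to \cite{Ha}). It has Thom classes, Euler classes $e(V)$, and Gysin maps satisfying base change and the projection formula. These are compatible with the induction isomorphisms $MU_G^*(G\times_{G'}X)\cong MU_{G'}^*(X)$. Any multiplicative theory with natural and multiplicative Thom classes receives a multiplicative transformation from $MU_G^*$, given by pulling back the Thom class along a representing map.

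Call an $H$-space \emph{cellular} if it has a finite filtration whose quotients are spheres of complex representations. Its homology and cohomology in such a theory are free on generators of even degree. Since $H$ is abelian, the Grassmannians and flag manifolds of its representations are cellular.

\subsection{Equivariant formal groups}

\begin{definition}[\cite{CGK1}, \cite{St}]
An \emph{$H$-equivariant formal group law} over a ring $k$ is a commutative formal group scheme $C$ with a homomorphism $\phi:\hat H\to C(k)$ and a \emph{coordinate} $t$, that is, a nonzerodivisor generating the ideal of the zero section. One requires that $C$ be the union of the subschemes
\[
D_W=\Bigl\{u: \prod_i t(u-\phi(\lambda_i))=0\Bigr\},
\]
where $W=\bigoplus_i\lambda_i$ runs over the representations of $H$. The partial products of the displayed equation form a basis of $\O(D_W)$. We put $e_\lambda=t(\phi(\lambda))$.
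\end{definition}

Let $L_H=MU_H^*(\pt)$ and $\Gamma_H=(MU\wedge MU)_H^*(\pt)$. There is such a law over $L_H$ with $\O(D_W)=MU_H^*(\P(W))$. Its addition comes from the tensor product, and $t$ is the Euler class of the tautological line bundle.

\begin{theorem}[Hausmann \cite{Ha}]\label{hausmann}
\leavevmode
\begin{enumerate}
\item The ring $L_H$ is concentrated in even degrees, and its $H$-equivariant formal group law is universal.
\item If $\lambda_1,\dots,\lambda_s$ generate the kernel of $\hat H\to\hat H'$ for a subgroup $H'\subset H$, then $L_{H'}=L_H/(e_{\lambda_1},\dots,e_{\lambda_s})$. If $H$ is a torus and the $\lambda_i$ are linearly independent, this sequence is regular.
\item The ring $\Gamma_H$ classifies such laws together with a second coordinate $t'$ for which $t'/t$ has value $1$ at zero.
\end{enumerate}
\end{theorem}

\begin{example}[\cite{St}, \cite{Li}]
Let $E$ be an elliptic curve over $k$ and let $\phi:\hat H\to E(k)$ be a homomorphism. The union $C(E,\phi)$ of the divisors $\sum_i[\phi(\lambda_i)]$ is a formal subgroup of $E$. A generator $t$ of $\O(-O)|_{C(E,\phi)}$ makes it an $H$-equivariant formal group law.
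\end{example}

\begin{notation}
Write $\O_m=\O(C^m)$. If $\ell$ is a primitive integral linear form in the $m$ variables, then $t(\ell)$ is a nonzerodivisor in $\O_m$, because an automorphism of $C^m$ carries $\ell$ to one of the variables. All denominators below are products of such elements. Put
\[
\Phi(u)=1/t(u),\qquad \Phi(u+\epsilon)=\sum_{i\geq0}\Phi_i(u)\,t(\epsilon)^i,
\]
where the second expression is the Taylor expansion at $\epsilon=0$. At the origin, $\Phi_i=(-1)^it^{-i-1}+\cdots$. Let $\partial f(u)$ be the coefficient of $t(\epsilon)$ in $f(u+\epsilon)$. Then $\partial$ is an invariant derivation, $\partial t\equiv1 \bmod t$, and $\omega=dt/\partial t$ is the dual invariant differential. For $f\in k((t))$, we write $\res f$ for the residue of $f\omega$.
\end{notation}

\subsection{Sheaf-valued elliptic cohomology}

Let $E$ be an elliptic curve over a ring $B$. We always assume that $\Spec B$ is flat over the moduli stack of formal groups. This holds for $B=\C$. It also holds when $B$ is \'etale over $\M$, since $\M$ is itself flat over that stack \cite[Ch.~4]{DFHH}. Put $E_H=\Hom(\hat H,E)$ and $\omega_E^*=\bigoplus_{i\in\Z}\omega_E^{i}$, where $\omega_E=\O(-O)|_O$ has degree $-2$.

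\begin{definition}\label{sheaf}
A \emph{sheaf theory for $E$} is a multiplicative cohomology theory $\G^*$ on finite $T$-complexes, with values in quasi-coherent graded algebras over $\O_{E_T}\otimes\omega_E^*$, having the following two properties.
\begin{enumerate}
\item The unit induces an isomorphism $\O_{E_H}\otimes\omega_E^*\cong\G^*(T/H)$ for each $H\subset T$.
\item A line bundle $\xi$ on $X$ determines a map $c_\xi:\Spec\G^0(X)\to E$. This map is natural, is additive under tensor products, and is the evident one when $\xi$ is a character. There is a natural isomorphism of $\G^*(X)$-modules
\[
\widetilde\G^*(X^\xi)\cong\G^*(X)\otimes c_\xi^*\O(-O).
\]
It is the suspension isomorphism when $\xi$ is trivial, and it identifies restriction to the zero section with the map induced by $\O(-O)\subset\O$.
\end{enumerate}
\end{definition}

\begin{remark}
These are among the standard properties of equivariant elliptic cohomology, going back to \cite{GKV}. They hold for Grojnowski's sheaves, made $2$-periodic and algebraised by GAGA (\cite{Gr}, \cite{Ga}), and for the homotopy sheaves of the Gepner--Meier theory \cite{GM}. In both cases the second property comes from the circle bundle $S(\xi)$. Its $T\times S^1$-equivariant cohomology is a sheaf on $E_T\times E$ which is finite over $E_T$ and pushes forward to $\G^*(X)$. The second projection gives $c_\xi$, and smashing with the sphere of the standard character of $S^1$ twists the sheaf by $\O(-O)$.
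\end{remark}

\section{Cobordism and flops}

In this section we define the flop relations. For abelian groups we then translate them into functional equations for the coordinate.

\begin{definition}
Let $V$ and $V'$ be $G$-vector bundles of the same rank $n\geq1$ over a finite complex $Y$. Let
\[
N(V,V')=\P\bigl(\O(-1)\otimes V'\oplus\C\bigr)\longrightarrow\P(V)\longrightarrow Y,
\]
and let $[N(V,V')]\in MU_G^*(Y)$ be the image of $1$ under the Gysin map. The \emph{flop class} is
\[
\Fl(V,V')=[N(V,V')]-[N(V',V)].
\]
The two terms are the two small resolutions of the fibrewise projective cone over $\P(V)\times_Y\P(V')$.

A \emph{tower} over $X$ is a composite $p:Y\to X$ of projective bundles of $G$-vector bundles. Let $I_G(X)\subset MU_G^*(X)$ be the subgroup generated by the classes $p_*(\alpha\cdot\Fl(V,V'))$, for all towers $p$, all $\alpha\in MU_G^*(Y)$ and all $V,V'$ over $Y$. We define $MU_G^*(X)/\mathrm{flops}$ to be $MU_G^*(X)/I_G(X)$, and write $I_G=I_G(\pt)$.
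\end{definition}

\begin{remark}\label{formal}
The subgroup $I_G(X)$ is an ideal. These ideals are preserved by pullbacks, by the Gysin maps of towers and by the induction isomorphisms. Taking trivial actions shows that $MU_G^*(X)/I_G(X)$ is an algebra over $MU^*/I_1$. Allowing flops along centres other than towers would give the same theory $h_G^*$ (Remark \ref{allflops}).
\end{remark}

\begin{lemma}\label{abelian}
For abelian $H$ we have $I_H(X)=I_H\cdot MU_H^*(X)$. A homomorphism $L_H\to k$ kills $I_H$ if and only if the corresponding law satisfies, for every $n$, the following identity on $C^{2n}$:
\begin{equation}\label{flop}
\sum_{i=1}^n\ \prod_{j\neq i}\Phi(a_j-a_i)\prod_{j}\Phi(a_i+b_j)
=\sum_{i=1}^n\ \prod_{j\neq i}\Phi(b_j-b_i)\prod_{j}\Phi(a_j+b_i).
\end{equation}
\end{lemma}

\begin{proof}
Over $\P(W)^{2n}$, let $V$ be the sum of the first $n$ tautological line bundles and $V'$ the sum of the others. As $W$ varies, the flop classes define an element $\Fl_n\in\O_{2n}$. Let $I'\subset L_H$ be the ideal generated by its coefficients in the bases of the rings $\O(D_W^{2n})$, for all $n$ and $W$. By Poincar\'e duality on the cellular manifold $\P(W)^{2n}$, each coefficient has the form $p_*(\alpha\Fl_n)$. Hence $I'\cdot MU_H^*(X)\subset I_H(X)$.

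For the reverse inclusion it suffices to show that $\Fl(V,V')\in I'\cdot MU_H^*(Y)$ when $Y=\mathrm{Gr}_n(W)^2$ and the bundles are tautological. Let $F$ be the flag manifold of $W$ and let $\pi:F^2\to Y$ be the projection. The $MU_H$-homology of a Grassmannian is generated by Bott--Samelson varieties, and these map to $F$. By Poincar\'e duality there is therefore a class $\beta$ with $\pi_*\beta=1$. Now $\Fl(V,V')=\pi_*(\beta\cdot\pi^*\Fl(V,V'))$. Both bundles split over $F^2$, so $\pi^*\Fl(V,V')$ is a pullback of $\Fl_n$. This proves the first assertion and shows that $I'=I_H$.

We compute $\Fl_n$ by the fixed point formula. The bundle $N(V,V')$ has $n(n+1)$ coordinate sections. The $n$ sections in the zero section $\P(V)$ contribute the left side of \eqref{flop}. The other $n^2$ sections contribute
\[
\sum_{i,l}\Phi(-a_i-b_l)\prod_{j\neq i}\Phi(a_j-a_i)\prod_{j\neq l}\Phi(b_j-b_l),
\]
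which is symmetric in $V$ and $V'$. So $\Fl_n$ is the difference of the two sides of \eqref{flop}. The denominators remain nonzerodivisors over any $k$, and the second assertion follows.
\end{proof}

\section{Elliptic curves and flops}

We now solve the equations \eqref{flop} over an arbitrary ring. In the first two subsections, $(C,\phi,t)$ is an $H$-equivariant formal group law over $k$ which satisfies them.

\subsection{The residue identities}

Let $\A\subset\O_1[1/t]$ be the $k$-algebra generated by the functions $\Phi_i(-u)\Phi_j(u)$ for $i,j\geq0$. It is stable under $\partial$, since the equation $\partial_u\Phi(u+\epsilon)=\partial_\epsilon\Phi(u+\epsilon)$ expresses $\partial\Phi_i$ as a linear combination of the $\Phi_j$. It contains
\[
x=-\Phi(-u)\Phi(u)=t^{-2}+\cdots,\qquad y=-\Phi(-u)\Phi_1(u)=-t^{-3}+\cdots.
\]
Both $t(u)$ and $t(-u)$ are coordinates, so $t^2x$ is a unit of $\O_1$. The role of the Cauchy kernel is played by
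\[
K(u,w)=\Phi(u-w)\Phi(w)/\Phi(u).
\]
Its expansion in powers of $t(w)$ begins with $t(w)^{-1}$. The coefficients are linear combinations of the functions $\Phi_i(u)/\Phi(u)$, and so lie in $\A[1/x]$.

\begin{lemma}\label{residue}
For every $f\in\A$,
\begin{align}
0&=\res f,\label{r0}\\
f(u)&=\res_w f(w)K(u,w),\label{r1}\\
f(u)K(v,u)+f(v)K(u,v)&=\res_w f(w)K(u,w)K(v,w).\label{r2}
\end{align}
\end{lemma}

\begin{proof}
Consider the form $\Omega=\prod_{i=1}^n\Phi(a_i-w)\Phi(w+b_i)\,\omega(w)$. The $i$th term on the right of \eqref{flop} is its residue at $w=-b_i$. The $i$th term on the left is minus its residue at $w=a_i$.

Let $n=m+r$ with $r\in\{0,1,2\}$. Call the last $r$ of the $a_i$ by the names $u,v$, and expand all the other variables at the origin. Let $k'$ be the ring obtained from $\O_r$ by inverting those of $t(u)$, $t(v)$, $t(u-v)$ which are present. Write $s_1,s_2,\dots$ for the variables $t(a_1),\dots,t(a_m),t(-b_1),\dots,t(-b_n)$, and write $t=t(w)$. Then
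\[
\Omega=\frac{g\,dt}{\prod_j(t-s_j)},\qquad g\in k'[[t,s]].
\]
By partial fractions, the sum of the residues at the points $t=s_j$ is the residue at $t=0$ of the expansion of $\Omega$ in $k'((t))[[s]]$. By \eqref{flop}, it equals the sum of the last $r$ terms on the left of \eqref{flop}.

Set $b_i=0$ for $i>m$, and take the coefficient of a monomial in the $t(a_i)$ and $t(b_i)$ with $i\leq m$. Dividing by $\Phi(u)$ if $r=1$, and by $\Phi(u)\Phi(v)$ if $r=2$, we obtain the three identities for a product of $m$ generators of $\A$.
\end{proof}

\subsection{The Weierstrass equation}

\begin{proposition}\label{weierstrass}
The monomials $x^i$ and $x^iy$ form a basis of $\A$, and there are unique elements $\mathsf a_i\in k$ such that
\begin{equation}\label{W}
y^2+\mathsf a_1xy+\mathsf a_3y=x^3+\mathsf a_2x^2+\mathsf a_4x.
\end{equation}
\end{proposition}

\begin{proof}
Suppose that the expansion of $f\in\A$ at the origin has at most a simple pole. By \eqref{r0} it has no pole, and by \eqref{r1} the function $f$ is constant on the whole of $C$. The monomials have poles of orders $0,2,3,4,\dots$ with leading coefficients $\pm1$, so they form a basis.

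The functions $y(-u)=t^{-3}+\cdots$ and $\Phi_1(-u)\Phi_1(u)=t^{-4}+\cdots$ lie in $\A$. Hence, for some constants,
\[
y(-u)=-(y+c_1x+\mathsf a_3),\qquad \Phi_1(-u)\Phi_1(u)=x^2+c_2y+\mathsf a_2x+\mathsf a_4.
\]
By definition, $-y(u)y(-u)=x\,\Phi_1(-u)\Phi_1(u)$. This is \eqref{W} with $\mathsf a_1=c_1-c_2$.
\end{proof}

The $\mathsf a_i$ are determined by expansions at the origin. They are therefore the images of universal elements $\mathsf a_i\in MU^*/I_1$ of degree $-2i$.

\begin{definition}\label{defS}
Let $\Delta\in\Z[\mathsf a_1,\dots,\mathsf a_4]$ be the discriminant of \eqref{W}, and let $\psi_n$ be the value of its $n$th division polynomial at $P=(0,0)$. Over a field in which $\Delta\neq0$, we have $\psi_n\neq0$ if and only if $nP\neq O$. Let $S\subset MU^*/I_1$ be the multiplicative set generated by $\Delta$ and all the $\psi_n$ for $n\geq 2$. Define
\[
h_G^*(X)=S^{-1}\bigl(MU_G^*(X)/I_G(X)\bigr),\qquad R_H=h_H^*(\pt).
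\]
\end{definition}

\subsection{The coefficient ring}

Let $E$ be an elliptic curve over $k$ with a homomorphism $\phi:\hat H\to E(k)$. Let $Z\in E(k)$ be disjoint from every $\phi(\lambda)$, and put $\L=\O(Z-O)$. A coordinate on $C(E,\phi)$ is then the same as a trivialisation of $\L$ over $C(E,\phi)$. Write $m,p_1,p_2:E\times E\to E$ for the sum and the projections.

\begin{definition}
The coordinate $t$ is a \emph{Baker--Akhiezer coordinate} if some isomorphism $p_1^*\L\otimes p_2^*\L\cong m^*\L$ on $E\times E$ carries $t(u)\otimes t(v)$ to $t(u+v)$. Equivalently, $t(u+v)/t(u)t(v)$ is the restriction of a rational function $c(u,v)$ with divisor
\begin{equation}\label{div}
p_1^*(Z-O)+p_2^*(Z-O)-m^*(Z-O).
\end{equation}
\end{definition}

\begin{theorem}\label{moduli}
The ring $(L_H/I_H)[\Delta^{-1}]$ classifies quadruples $(E,Z,\phi,t)$ as above in which $t$ is a Baker--Akhiezer coordinate. Such quadruples have no nontrivial automorphisms. The ring $R_H$ classifies those for which $Z$ has infinite order in every fibre.
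\end{theorem}

\begin{proof}
Let $(C,\phi,t)$ satisfy \eqref{flop}, with $\Delta$ invertible. Let $E$ be the curve \eqref{W} and put $Z=-P$. By Proposition \ref{weierstrass}, $\A=\O(E\setminus O)$.

\emph{Step 1: the map to $E$.} Since $y=-x\,\partial t/t$, we have $[x:y:1]=[t:-\partial t:t/x]$. The last three entries lie in $\O_1$ and generate the unit ideal, so they define a point $j\in E(\O_1)$. The scheme $j^{-1}(O)$ is cut out by $t$. The point $j$ is disjoint from $\pm P$, because $t^2x$ is a unit.

The derivation $\partial$ of $\A$ is a vector field on $E\setminus O$. Since $-x/y=t+\cdots$, it is regular and nonvanishing along $O$. It is therefore a generator of the invariant vector fields on $E$. In particular, $\partial x$ and $\partial y$ generate the unit ideal of $\A$.

\emph{Step 2: the sections $j(u)$ and $j(v)$ are disjoint wherever $t(u-v)\neq0$.} Subtract $f(u)$ times the case $f=1$ of \eqref{r2} from the general case. This gives
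\[
(f(v)-f(u))K(u,v)=Q_f(u,v):=\res_w\,(f(w)-f(u))K(u,w)K(v,w).
\]
The function $Q_f$ comes from $\A[1/x]\otimes\A[1/x]$, so its value depends only on $j(u)$ and $j(v)$. Restricting the left side to the diagonal gives $Q_f(u,u)=-\partial f(u)$.

Suppose that $t(u-v)\neq0$ and $j(u)=j(v)$ at a point of $\Spec\O_2$. If $j(u)=O$ there, then $t(u)=t(v)=0$, which forces $t(u-v)=0$. So $t(u)$ and $t(v)$ are nonzero, and $K(u,v)$ is regular at the point. Then
\[
0=Q_f(u,v)=Q_f(u,u)=-\partial f(u)
\]
for both $f=x$ and $f=y$. This contradicts Step 1.

\emph{Step 3: $j$ is a homomorphism.} In \eqref{flop} take $n=2$ and $(a_1,a_2,b_1,b_2)=(u,\epsilon,v,0)$. The constant term in $t(\epsilon)$ is
\begin{equation}\label{add}
(x(u)-x(v))\,\Phi(u+v)=\Phi(u)\Phi_1(v)-\Phi_1(u)\Phi(v).
\end{equation}
Put $w=-u-v$ and $\nu=\Phi(-u)\Phi(-v)\Phi(-w)$. Multiplying \eqref{add} by $\Phi(-u)\Phi(-v)$ gives $(x(u)-x(v))\nu=x(u)y(v)-y(u)x(v)$. As $\nu$ is symmetric in $u,v,w$, it follows that
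\[
\frac{y(u)-\nu}{x(u)}=\frac{y(v)-\nu}{x(v)}=\frac{y(w)-\nu}{x(w)}.
\]
Thus $j(u)$, $j(v)$ and $j(w)$ lie on a line with $y$-intercept $\nu$.

Invert the values of $t$ at $u$, $v$, $w$, $u-v$, $v-w$ and $w-u$. These six forms are primitive, so $\O_2$ embeds in the resulting ring. Over that ring the three collinear sections are disjoint by Step 2, and so their sum is $O$. Since $E$ is separated, the same holds over $\O_2$. Hence $j(u+v)=j(u)+j(v)$.

\emph{Step 4: the quadruple.} By Steps 1 and 3, the preimage under $j$ of the section $j\phi(\lambda)$ is cut out by $t(u-\phi(\lambda))$. So $j$ maps $D_W$ to the divisor $\sum_i[j\phi(\lambda_i)]$. Filter both coordinate rings by the ideals of the partial sums. On each graded piece we obtain a surjection of invertible $k$-modules, so this map of divisors is an isomorphism. Therefore $C\cong C(E,j\phi)$.

From the definitions, $t(u+v)/t(u)t(v)=x(u)x(v)/\nu$. By Step 3, $\nu$ is the restriction of the intercept of the chord, which is a rational function on $E\times E$. The chord passes through a section $p$ exactly along the divisor $p_1^*[p]+p_2^*[p]+m^*[-p]$. The divisor of the intercept is this divisor for $p=P$ minus this divisor for $p=O$. Since $x$ has divisor $[P]+[-P]-2[O]$, the function $x(u)x(v)/\nu$ has divisor \eqref{div}. So $t$ is a Baker--Akhiezer coordinate.

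\emph{Step 5: the converse.} Let $(E,Z,\phi,t)$ be a quadruple and put $C=C(E,\phi)$. Since $C$ lies in the affine scheme $E\setminus Z$, the variables on $C^m$ are points of $E(\O_m)$. For two such variables $a,b$, put
\[
\Psi_{a,b}(w)=c(a-w,w+b)/t(a+b).
\]
This is a rational function on $E$ over $\O_2$ with divisor $[a-Z]+[Z-b]-[a]-[-b]$. Its restriction to $C$ is $\Phi(a-w)\Phi(w+b)$. After inverting the denominators in \eqref{flop}, the form $\prod_i\Psi_{a_i,b_i}\,\omega$ has simple poles along $2n$ disjoint sections of $E$. The residue theorem on $E$ now gives \eqref{flop}.

Expand $\Psi_{0,b}$ in powers of $t(b)$. This shows that
\begin{equation}\label{ideal}
\text{$\Phi(-w)\Phi_i(w)$ is a regular function on $E\setminus O$ which vanishes at $-Z$.}
\end{equation}
In particular, $x$ and $y$ are Weierstrass coordinates on $E$ in which $-Z=(0,0)$. So $\Delta$ is invertible, and Steps 1--4 return the given quadruple. An automorphism of the quadruple fixes $x$ and $y$, and is trivial. The theorem follows from Theorem \ref{hausmann} and Lemma \ref{abelian}.
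\end{proof}

\begin{proposition}\label{flat}
The map from $\Spec R_H$ to the stack of triples $(E,\phi,\omega)$, where $\omega$ generates $\omega_E$, is faithfully flat. Hence so is $q:\Spec R_H\to\E_H$.
\end{proposition}

\begin{proof}
The map is given by $\omega=dt|_O$. Fix a triple over a ring $k$. The admissible points $Z$ form the complement in $E$ of the divisors $[\phi(\lambda)]$ and $E[n]$. This complement is a filtered intersection of affine open subschemes. It is flat over $k$, and it contains the generic point of every fibre.

Now fix $Z$ as well. The generator $\omega$ trivialises $\L|_O$. By the theorem of the square, there is a unique isomorphism $p_1^*\L\otimes p_2^*\L\cong m^*\L$ compatible with this trivialisation. By uniqueness it is commutative and associative. Convolution therefore makes
\[
\mathcal D=\varinjlim_W\ \Gamma(D_W,\L)^\vee
\]
a commutative $k$-algebra, where $D_W=\sum_i[\phi(\lambda_i)]$. An algebra map $\mathcal D\to k'$ is a multiplicative section of $\L$ over $C_{k'}$ with value $\omega$ at the origin. Such a section vanishes nowhere, so it is exactly a Baker--Akhiezer coordinate with differential $\omega$.

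The modules $\Gamma(D_W,\L)^\vee$ are finite projective, and the transition maps are split injections. The unit of $\mathcal D$ is the term with $D_W=O$. Hence $\mathcal D$ is faithfully flat over $k$.
\end{proof}

For $E$ over $B$, define $R_H^E$ by $\Spec R_H^E=\Spec R_H\times_\M\Spec B$. This scheme is faithfully flat over $E_H$.

\section{The cohomology theory $h_G^*$}

We first prove exactness for tori. We then show that $h_G^*$ is a retract of a torus-equivariant theory.

\subsection{Tori}

By Lemma \ref{abelian}, $h_T^*(X)=R_T\otimes_{L_T}MU_T^*(X)$.

\begin{proposition}\label{exact}
Let $R$ be $R_T$ or $R_T^E$. Then $X\mapsto R\otimes_{L_T}MU_T^*(X)$ is a cohomology theory on finite $T$-complexes.
\end{proposition}

\begin{proof}
By Theorem \ref{hausmann}(3), $\Gamma_T$ is a localisation of a polynomial ring over $L_T$ through either unit, and $\Gamma_T\otimes_{L_T}L_H=\Gamma_H$. The units have a retraction, so they are faithfully flat. For either unit, the map
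\begin{equation}\label{coop}
\Gamma_T\otimes_{L_T}MU_T^*(X)\longrightarrow(MU\wedge MU)_T^*(X)
\end{equation}
is thus a map of cohomology theories which is an isomorphism on orbits, and hence on all finite complexes. Let $R'=R\otimes_{L_T}\Gamma_T$, formed with the first unit, and regard it as an $L_T$-algebra through the second. We obtain a natural isomorphism
\[
R'\otimes_R\bigl(R\otimes_{L_T}MU_T^*(X)\bigr)\cong R'\otimes_{L_T}MU_T^*(X).
\]
Since $R'$ is faithfully flat over $R$, it suffices to prove that $R'$ is flat over $L_T$.

Call an $L_T$-module $N$ \emph{good} if $\Tor_i^{L_T}(N,R')=0$ for all $i>0$. Good modules are closed under extensions, filtered colimits and kernels of surjections. We show that every $L_H$-module is good, for each subgroup $H\subset T$. Subgroups of $T$ satisfy the descending chain condition, so we may assume this for the proper subgroups of $H$.

Choose a basis $\lambda_1,\dots,\lambda_s$ of the kernel of $\hat T\to\hat H$. The corresponding map $\E_T\to\E^s$ is flat. By Proposition \ref{flat}, the $e_{\lambda_i}$ form a regular sequence on $R$, and so on $R'$. The two images of $e_\lambda$ in $R'$ differ by a unit. With Theorem \ref{hausmann}(2), this gives
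\[
\Tor_i^{L_T}(N,R')=\Tor_i^{L_H}(N,R'\otimes_{L_T}L_H)
\]
for every $L_H$-module $N$.

Let $\Sigma$ be the multiplicative set generated by the $e_\lambda$ with $0\neq\lambda\in\hat H$. After inverting $\Sigma$, the group $C$ is the product of $\hat H$ and an ordinary formal group. A coordinate on $C$ then consists of a coordinate on that formal group and an invertible power series for each $\lambda\neq0$. Let $\Pi$ be the ring classifying these power series, and put $\bar R=\Sigma^{-1}(R\otimes_{L_T}L_H)$. The map $\Sigma^{-1}L_H\to\Sigma^{-1}(R'\otimes_{L_T}L_H)$ is then the tensor product of $\Pi$ with
\[
L_1\longrightarrow\bar R\otimes_{L_1}\Gamma_1.
\]
This map is flat. Indeed, $\E_H$ is flat over $\M$, so Proposition \ref{flat} shows that $\bar R$ is flat over the moduli stack of formal groups. Thus $\Sigma^{-1}N$ is good.

A $\Sigma$-torsion module is a filtered colimit of iterated extensions of modules over the rings $L_H/e_\lambda=L_{\ker\lambda}$. It is good by induction. So the kernel and cokernel of $N\to\Sigma^{-1}N$ are good, and therefore $N$ is good. The case $H=T$ is the required flatness.
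\end{proof}

\subsection{Projective bundles}

When $G$ is not abelian, the projective space of a representation may have no fixed points, and there is no evident class on it with integral $1$. Modulo flops such a class always exists.

\begin{proposition}\label{surjective}
Let $V$ be a $G$-vector bundle of rank $n\geq1$ over a finite complex $X$. Then the Gysin map $\pi_*:h_G^*(\P(V))\to h_G^*(X)$ is surjective.
\end{proposition}

\begin{proof}
The image of $\pi_*$ is an ideal. If it is proper, there is a homomorphism from $h_G^{\mathrm{even}}(X)$ to a field $k$ which kills the even part of this ideal. Since $k$ is an $R_1$-algebra, Theorem \ref{moduli} gives an elliptic curve $E$ over $k$, a point $Z$ of infinite order and a Baker--Akhiezer coordinate $t$.

Let $\xi$ be the tautological line bundle on $\C\P^\infty$, with trivial action. The class of the bundle $\P(V\otimes\xi\oplus\C)$ over $X\times\C\P^\infty$ is a power series $\gamma$ in $t=e(\xi)$, with coefficients in $MU_G^{\mathrm{even}}(X)$. We show that its image in $k[[t]]$ is both nonzero and zero.

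Let $p:\P(V\oplus\C)\to X$ be the projection and let $i$ be the zero section. The complement of the hyperplane $\P(V)$ retracts onto the zero section, and $i^*i_*1=e(V)$. So $i_*1-p^*e(V)$ vanishes on this complement, and is pushed forward from $\P(V)$. Applying $p_*$, we find that $1-e(V)\gamma(0)$ lies in the image of $\pi_*$. Hence $\gamma(0)\neq0$ in $k$.

Next, let $V'$ be the sum of the tautological line bundles over $X\times(\C\P^N)^n$, with Euler classes $t(b_1),\dots,t(b_n)$, and let $N$ tend to infinity. The coefficients of $\Fl(V,V')$ as a power series in the $t(b_j)$ lie in $I_G(X)$. The coefficients of $[N(V,V')]$ lie in the image of $\pi_*$, since $N(V,V')$ maps to $\P(V)$. So $[N(V',V)]$ vanishes over $k$. By the fixed point formula on $\P(V')$, and partial fractions as in Lemma \ref{residue},
\[
[N(V',V)]=\sum_i\gamma(b_i)\prod_{j\neq i}\Phi(b_j-b_i)=-\res_w\,\gamma(w)\prod_{j=1}^n\Phi(b_j-w).
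\]
Taking coefficients, we obtain in $k$
\begin{equation}\label{orth}
\res_w\,\gamma(w)\,\Phi_{i_1}(-w)\cdots\Phi_{i_n}(-w)=0\qquad\text{for all }i_1,\dots,i_n\geq0.
\end{equation}

By \eqref{ideal}, the functions $\Phi(w)\Phi_i(-w)$ lie in the maximal ideal $\mathfrak m\subset\O(E\setminus O)$ of the point $Z$. They have poles of orders $2,3,4,\dots$, so they form a basis of $\mathfrak m$. Their $n$-fold products therefore span $\mathfrak m^n$, and \eqref{orth} says that $\res(\gamma\,t^nf)=0$ for all $f\in\mathfrak m^n$.

By Riemann--Roch, $H^0(E,\O((n+d)[O]-n[Z]))$ has dimension $d$ for every $d\geq1$. This also holds for $d=0$, because $nZ\neq O$. Hence, for every $d\geq1$, there is an $f\in\mathfrak m^n$ such that $t^nf$ has a pole of order exactly $d$. It follows that $\gamma=0$ in $k[[t]]$, which is a contradiction.
\end{proof}

\begin{theorem}\label{main}
For every compact Lie group $G$, the functor $h_G^*$ is a multiplicative cohomology theory on finite $G$-complexes, with Thom isomorphisms and induction isomorphisms. If $G\subset U=U(n)$, and $F=U/T$ is the flag manifold, then
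\[
h_G^*(X)\longrightarrow h_G^*(X\times F)\rightrightarrows h_G^*(X\times F\times F)
\]
is a split equaliser, and $h_G^*(X\times F)\cong h_T^*(U\times_GX)$.
\end{theorem}

\begin{proof}
The induction isomorphisms were noted in Remark \ref{formal}. They give
\[
h_G^*(X\times F)\cong h_U^*\bigl((U\times_GX)\times U/T\bigr)\cong h_T^*(U\times_GX).
\]
By Proposition \ref{exact}, this is a cohomology theory in $X$.

The map $p:F\to\pt$ is a tower. By Proposition \ref{surjective}, there is a class $\beta\in h_G^*(F)$ with $p_*\beta=1$. Then $\alpha\mapsto p_*(\beta\alpha)$ is a natural retraction of $p^*:h_G^*(X)\to h_G^*(X\times F)$. The reduced functor $\widetilde h_G^*$ is thus a retract of an exact functor, and so it is exact on cofibre sequences.

Since $p^*$ is injective, $h_G^*(X)$ is the image of $MU_G^*(X)\to h_T^*(U\times_GX)$, localised at $S$. That map commutes with suspension isomorphisms and Thom isomorphisms. Hence both descend to $h_G^*$.

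Finally, suppose that the two pullbacks of $\alpha\in h_G^*(X\times F)$ agree. Multiply them by $\beta$ in the first copy of $F$, and push forward along that copy. This gives $\alpha=p^*p_*(\beta\alpha)$, so the diagram is a split equaliser.
\end{proof}

\begin{remark}\label{allflops}
The Gysin map of a complex-oriented map of closed $G$-manifolds is composed of Thom isomorphisms and a pullback, so it descends to $h_G^*$. Suppose that two complex-oriented $G$-manifolds over $X$ are related by a flop with centre $f:Y\to X$. By cutting and pasting as in \cite[Lemma 2.1]{To}, their difference is $f_*\Fl(V,V')$. They therefore have the same class in $h_G^*(X)$, whether or not $f$ is a tower.
\end{remark}

\section{The comparison map}

Let $\G^*$ be a sheaf theory for $E$. In this section we construct Thom classes in its pullback to $R_T^E$, and show that the resulting map from cobordism induces the isomorphism of Theorem \ref{C}.

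The differential $dt|_O$ maps $\Spec R_T^E$ to $\Spec(\O_{E_T}\otimes\omega_E^*)$. Let $q^*\G^*(X)$ be the graded $R_T^E$-algebra obtained by pulling back $\G^*(X)$ along this map. It is a cohomology theory in $X$, by Proposition \ref{flat}. The next lemma adapts an argument of Cole, Greenlees and Kriz \cite{CGK2}.

\begin{lemma}\label{thom}
The theory $q^*\G^*$ has natural and multiplicative Thom classes for all $T$-vector bundles. Its equivariant formal group law is the tautological law $(C,\phi,t)$ over $R_T^E$.
\end{lemma}

\begin{proof}
Let $\xi\subset X\times W$ be a line bundle, where $W=\bigoplus_i\lambda_i$. The bundle $\bigoplus_i\xi^{-1}\otimes\lambda_i$ has a nowhere vanishing section, so restriction from its Thom space to $X$ is zero. By Definition \ref{sheaf}(2), this means that $c_\xi$ factors through $D_W$. The coordinate $t$ therefore generates $c_\xi^*\O(-O)$, and defines a Thom class for $\xi$ with Euler class $t(c_\xi)$.

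Products give Thom classes for sums of line bundles, and in particular for representations. So cellular spaces have free cohomology in even degrees. The maps $c_\xi$ identify $q^*\G^*(\P(W)^n)$ with $\O(D_W^n)$, because the partial products of Euler classes give a basis on both sides. This identifies the formal group law.

It remains to treat the tautological bundle $V$ over $Y=\mathrm{Gr}_n(W)$. Let $Y_1\to Y$ be its flag bundle and put $Y_2=Y_1\times_YY_1$. We claim that
\[
q^*\widetilde\G^*(Y^V)\longrightarrow q^*\widetilde\G^*(Y_1^V)\rightrightarrows q^*\widetilde\G^*(Y_2^V)
\]
is an equaliser. Filter $Y$ by Schubert cells. Over one cell, $Y_1$ is a product with a flag manifold, and this flag manifold has a $T$-fixed point. So each filtration quotient gives a split equaliser. All the groups are concentrated in even degrees, so the claim follows by induction along the filtration.

Over $Y_1$ the bundle $V$ splits and has a product Thom class. To see that its two pullbacks to $Y_2$ agree, it suffices to consider the flag bundle of the sum of the tautological lines over $\P(W)^n$, in the limit over $W$. The two product classes agree on the $n!$ coordinate flags. Restriction to these flags is injective, since the Euler classes of the relative Bruhat cells are products of the nonzerodivisors $t(u_i-u_j)$.

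The product class thus descends uniquely to $Y$. It is a Thom class on each orbit, since $Y_1$ has a section there, and so it is a Thom class. Uniqueness, applied to Grassmannians and to products of two of them, gives naturality and multiplicativity.
\end{proof}

\begin{theorem}\label{comparison}
There is a multiplicative isomorphism of cohomology theories on finite $T$-complexes
\[
h_T^*(X)\otimes_{R_T}R_T^E\cong q^*\G^*(X).
\]
\end{theorem}

\begin{proof}
Lemma \ref{thom} gives a multiplicative transformation $MU_T^*\to q^*\G^*$ which preserves Thom classes. On a point it classifies the law $(C,\phi,t)$, so it is the structure map $L_T\to R_T^E$. We obtain a natural map
\[
h_T^*(X)\otimes_{R_T}R_T^E=R_T^E\otimes_{L_T}MU_T^*(X)\longrightarrow q^*\G^*(X).
\]
The source is a cohomology theory by Proposition \ref{exact}. For $X=T/H$, both sides are the quotient of $R_T^E$ by the $e_\lambda$ with $\lambda|_H=0$. This follows from Theorem \ref{hausmann}(2) on the left and Definition \ref{sheaf}(1) on the right. The map is therefore an isomorphism on orbits, and hence on all finite complexes.
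\end{proof}

\begin{remark}\label{descent}
Over $\Spec R_T^E\times_{E_T}\Spec R_T^E$, the group $C$ has two coordinates $t$ and $t'$. After using the grading to rescale $t'$, they define a point of $\Gamma_T$. The isomorphisms \eqref{coop} then identify the two pullbacks of the left side of Theorem \ref{comparison}. The product of the Thom classes for $t$ and $t'$ defines a transformation on $(MU\wedge MU)_T^*$ which extends both comparison maps. So this identification is the canonical descent datum on $q^*\G^*(X)$. By faithfully flat descent, cobordism determines the sheaf $\G^*(X)$ itself.
\end{remark}

We finish with the equivariant form of Totaro's theorem on the kernel of the elliptic genus. Let $\sigma$ be the Weierstrass function of a lattice $\Lambda\subset\C$. For $z,\kappa\in\C$, put
\[
f(u)=e^{\kappa u}\,\frac{\sigma(u)\sigma(z)}{\sigma(z-u)}.
\]
Let $v\in\Hom(\hat T,\C)$ and $\chi\in\Hom(\hat T,\C^\times)$. For a closed stably complex $T$-manifold $M$, define
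\[
\varphi(M)=\sum_{M'}\int_{M'}\ \prod_i\frac{x_i}{f(x_i)}\ \prod_j\frac{1}{\chi(\lambda_j)\,f(y_j+v(\lambda_j))}.
\]
The sum is over the components $M'$ of $M^T$. The $x_i$ are the Chern roots of $M'$, and the $y_j$ are the Chern roots of its normal bundle, with weights $\lambda_j$.

\begin{corollary}
The class of $M$ vanishes in $h_T^*(\pt)$ if and only if $\varphi(M)$ vanishes identically as a function of $(\Lambda,z,\kappa,v,\chi)$.
\end{corollary}

\begin{proof}
By Proposition \ref{flat}, $R_T$ embeds in the ring $R^\circ$ obtained by inverting the nonzero integers and the $e_\lambda$ with $\lambda\neq0$. Over $R^\circ$ we have $C\cong\hat T\times\hat{\mathbb G}_a$. For given $(E,Z,\phi,\omega)$, the Baker--Akhiezer coordinates then form a torsor under the smooth group $\Hom(C,\mathbb G_m)=\Hom(\hat T,\mathbb G_m)\times\mathbb G_a$. So $R^\circ$ is reduced. It is also a countable $\Q$-algebra, so its elements are detected by homomorphisms to $\C$.

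The function $f(u+u')/f(u)f(u')$ is doubly periodic in each variable and has divisor \eqref{div}. The homomorphisms $R^\circ\to\C$ are therefore given by
\[
E=\C/\Lambda,\qquad Z=z,\qquad \phi=v,\qquad t(\phi(\lambda)+u)=\chi(\lambda)f(v(\lambda)+u),
\]
with the parameters outside countably many divisors. By the fixed point formula \cite{tD}, such a homomorphism sends $[M]$ to $\varphi(M)$.
\end{proof}

\end{document}
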